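# Definable tree decompositions for all structures of bounded width

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bojańczyk conjectured that every class of structures obtainable from trees by a transduction in counting monadic second-order logic (CMSO) can be encoded back into trees by such a transduction. Siebertz recently proved this for graphs. We prove the conjecture in full, including relations of any arity, hypergraphs and matroids. Hence recognizability equals CMSO-definability on every class of bounded width. We also prove the conjecture of Bojańczyk and Ohlmann that rank-decreasing transductions on such classes are sub-definable.

## 1. Introduction

### The problem

Structures are finite and nonempty, vocabularies are finite, and relations may take elements and subsets as arguments. Trees are rooted, unordered and unranked, with labels from a finite alphabet.

Following Bojańczyk [B], a class has *bounded MSO width* if it is contained in the image of the class of trees under a CMSO transduction. A property is *recognizable* if its preimage under every CMSO transduction from trees is a recognizable (equivalently, CMSO-definable) tree language. Bojańczyk conjectured that every class of bounded MSO width has *definable tree decompositions*: one CMSO transduction encodes it into a class of trees, and another decodes it.

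The main previously known cases are:

- graphs of bounded treewidth, which settled Courcelle's conjecture (Bojańczyk and Pilipczuk [BP]);
- graphs of bounded linear clique-width (Bojańczyk, Grohe and Pilipczuk [BGP]);
- matroids of bounded path-width over a finite field, given with a representation [B] or without one (Campbell, Guillon, Kanté, Kim and Oum [CGKKO]);
- graphs of rank-width at most two (Kalampakas [K]), and then all graphs of bounded clique-width (Siebertz [Si], November 2026).

These proofs use vertex separators, cut-rank or a linear representation. A general structure comes with none of these. To my knowledge, the conjecture was open even for one ternary relation.

### Results

A *system* of arity $r$ on $V$ is a set $H\subseteq\Sigma^V$, where $\Sigma=\{0,1\}^r$. Equivalently, it is an $r$-ary relation on subsets of $V$. Every structure is MSO-interdefinable with a system on the same universe: represent elements by singletons, and merge the relations using extra coordinates equal to $\emptyset$ or $V$. We therefore work with systems.

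For $X\subseteq V$ and $a,a'\in\Sigma^X$, write $a\sim_Xa'$ if
$$ab\in H\iff a'b\in H\qquad\text{for all }b\in\Sigma^{V\setminus X}.$$
The *index* $\iota_H(X)$ is the number of classes of $\sim_X$.

A *decomposition* of $V$ is a laminar family of nonempty sets, called *nodes*, that contains $V$ and all singletons. It forms a tree under inclusion. Let $f$ be a function on subsets of $V$.

- A node is *$w$-flat* if $f\le w$ on every union of its children.
- The decomposition has *$f$-width* at most $w$ if all its internal nodes are $w$-flat.
- The *branch-width* $\operatorname{bw}(f)$ is the least $k$ such that $f\le k$ on all nodes of some binary decomposition.

**Theorem 1.** For all $r,k$ there are a number $w$ and an MSO formula $\varphi(X,\bar P)$, without counting, with the following property. If $H$ is an $r$-ary system with $\operatorname{bw}(\iota_H)\le k$, then for some set parameters $\bar P$ the family $\{X:H\models\varphi(X,\bar P)\}$ is a decomposition of $\iota_H$-width at most $w$.

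**Theorem 2 (Bojańczyk's conjecture).** Let $\mathcal C$ have bounded MSO width. There are CMSO transductions Enc, from structures to trees, and Dec, from trees to structures, such that:

1. Enc has an output on every member of $\mathcal C$;
2. whenever Enc outputs $T$ on any structure $A$, we have $\mathrm{Dec}(T)\cong A$.

Consequently, every recognizable property agrees on $\mathcal C$ with a CMSO sentence. A class of bounded MSO width is recognizable if and only if it is CMSO-definable.

Theorem 2 applies to matroids of bounded branch-width that are representable over a fixed finite field and are given only by their independent sets. It also applies to matroids of bounded branch-width in any pigeonhole class of Funk, Mayhew and Newman [FMN], such as bicircular or lattice path matroids.

**Theorem 3.** For all $r,r',k$ and every nondecreasing $f:\mathbb N\to\mathbb N$, there is a CMSO formula $\psi$ with the following property. Let $H,H'$ be systems of arities $r,r'$ on the same set. If $\operatorname{bw}(\iota_H)\le k$ and $\iota_{H'}\le f\circ\iota_H$, then $\psi$ defines $H'$ in $H$ for some choice of set parameters.

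Bojańczyk and Ohlmann [BO] proved this for inputs that are trees or have bounded treewidth. They conjectured the extension to bounded clique-width and to structures beyond graphs.

### Method

We start from the pruning argument in Sankaran's finitary Löwenheim–Skolem theorem [Sa]. It colours the nodes of a tree by an equivalence relation of finite index, then jumps from a node to a lowest descendant of the same colour. We use it to bound the connectivity of a set, rather than the size of a model (Lemma 9).

Together with a Hessian construction, this replaces $\iota_H$ by an equivalent function that is both submodular and MSO-definable (Section 3). Section 4 constructs definable decompositions for such functions. Section 5 recovers the structure from its decomposition. None of the earlier cases of the conjecture is used, and we do not optimize $w$.

## 2. Preliminaries

We use the standard facts that CMSO transductions compose, have a normal form, and preserve CMSO-definability under preimages [CE].

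A family of sets is *definable* if it equals $\{X:\varphi(X,\bar P)\}$ for some set parameters $\bar P$, where the MSO formula $\varphi$ depends only on the constants currently fixed. We write $f\preceq g$ if $f\le h\circ g$ for a nondecreasing function $h$ depending only on those constants.

**Lemma 4 (composition).** If a fixed CMSO formula, possibly with parameters, defines $H'$ in $H$, then $\iota_{H'}\preceq\iota_H$.

*Proof.* Use only set variables and induct on the formula. At a set $X$, an atom involving $H$ has index at most $\iota_H(X)$, and the other atoms have bounded index. Negation preserves the index, and conjunction at most multiplies indices. Existential quantification turns index $n$ into index at most $2^n$: record the set of classes of all extensions of an assignment on $X$. Fixing a parameter does not increase the index. ∎

It follows that bounded MSO width implies bounded $\operatorname{bw}(\iota_H)$; compare [B, Theorem 3.3]. Indeed, represent the colours of the transduction by labels and its copies by pendant leaves. The output is then defined inside a labelled tree by a fixed formula. The vertex set of this tree has a binary decomposition into singletons and unions of sibling subtrees, all of bounded index. Apply Lemma 4 and intersect the decomposition with the output universe.

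### Working at all nodes at once

The next lemma is essentially due to Campbell and Köhler [CK]. We give a short proof based on their alternating subtrees.

**Lemma 5.** Every subfamily of a definable decomposition is definable.

*Proof.* Let $X=X_0\subsetneq\dots\subsetneq X_d=V$ be the ancestors of a node. The parity of $d$ is MSO-definable: guess a set that alternately contains and avoids $X_0,X_1\setminus X_0,\dots,X_d\setminus X_{d-1}$. So it suffices to treat the non-root nodes of one parity. Call nodes of this parity OR-nodes and the others AND-nodes.

Working downwards, give each AND-node one colour and each OR-node two colours from $\{1,\dots,6\}$. The root is coloured arbitrarily.

- An internal OR-node with colours $\{\alpha,\beta\}$ gives $\{\alpha\}$ to one child and $\{\beta\}$ to the others.
- An internal AND-node with colour $\alpha$ gives each child a pair $\{\alpha,\beta\}$ with $\beta\ne\alpha$. We choose $\beta\le3$ exactly when the child is in the subfamily, and we ensure that the $\beta$'s are not all equal.

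Colour sets are then unions at OR-nodes and intersections at AND-nodes.

Let $P_\alpha$ be the set of leaves having colour $\alpha$. A node $X$ has colour $\alpha$ exactly when there is a nonempty $Z\subseteq X\cap P_\alpha$ with this property: whenever $Z$ meets an internal AND-node contained in $X$, it meets all children of that node. Thus the colours are definable. A non-root OR-node belongs to the subfamily exactly when the colour it does not share with its parent is at most $3$. ∎

A *local construction* at a node $X$ is a fixed MSO formula defining a laminar family of unions of children of $X$. It may use boundedly many bits and sets of children as parameters. Each node has at most one parent, so Lemma 5 encodes the parameters for all nodes simultaneously. Therefore **applying a local construction at any collection of nodes of a definable decomposition gives a definable decomposition.**

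### Connectivity functions

A *connectivity function* on $V$ is an integer-valued submodular function $\kappa$ with $\kappa(\emptyset)=0$ and $\kappa(X)=\kappa(V\setminus X)$. We call $\kappa(X)$ the *order* of $X$. Such a function is nonnegative and satisfies
$$\begin{aligned}\kappa(X)+\kappa(Y)&\ge\kappa(X\cap Y)+\kappa(X\cup Y),\\ \kappa(X)+\kappa(Y)&\ge\kappa(X\setminus Y)+\kappa(Y\setminus X).\end{aligned}\tag{1}$$

A binary decomposition can be viewed as an unrooted cubic tree. We use the standard fact that, for any set $Z$ of at least two leaves, some edge has at least $|Z|/3$ elements of $Z$ on each side.

## 3. A definable connectivity function

### 3.1 The Hessian

Introduce variables $z_{v,i}$ for $v\in V$ and $1\le i\le r$, and put
$$p_H=\sum_{a\in H}\ \prod_{v,i}z_{v,i}^{\,a(v)_i}.$$
Let $\kappa_H(X)$ be the rank over $\mathbb Q(z)$ of the matrix
$$\left(\frac{\partial^2p_H}{\partial z_{u,i}\,\partial z_{v,j}}\right),$$
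whose rows are the pairs $(u,i)$ with $u\in X$ and whose columns are the pairs $(v,j)$ with $v\notin X$.

This is a connectivity function, because the Hessian is symmetric and every matrix satisfies (see [OS1])
$$\operatorname{rk}M[A,B]+\operatorname{rk}M[A',B']\ge\operatorname{rk}M[A\cap A',B\cup B']+\operatorname{rk}M[A\cup A',B\cap B'].$$

Mixed Hessian rank is a classical lower bound on communication [A]. Multilinearity will also give an upper bound.

**Lemma 6.** Let $K$ have characteristic zero. If a finite family of multilinear polynomials in $K[x]$ has Jacobian rank $d$, then its $K$-linear span has dimension at most $2^d$.

*Proof.* Fix a monomial order. Choose a basis of the span consisting of monic polynomials with distinct leading monomials. Their leading exponent vectors are distinct $0/1$-vectors. If these vectors span a space of dimension $e$, there are at most $2^e$ of them, since projection onto some $e$ coordinates is injective on that space.

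Choose basis polynomials $f_1,\dots,f_e$ with independent leading exponents $\alpha_1,\dots,\alpha_e$. Choose $e$ coordinates $j$ such that $\det(\alpha_{ij})\ne0$. In $\det(x_j\,\partial f_i/\partial x_j)$, the coefficient of $x^{\alpha_1+\dots+\alpha_e}$ is $\det(\alpha_{ij})$. Hence $d\ge e$. ∎

**Lemma 7.** For every $X$,
$$\kappa_H(X)\le\iota_H(X)\le2^{2^{2^{\kappa_H(X)}}}.$$

*Proof.* Let $x$ and $y$ denote the variables belonging to $X$ and to $V\setminus X$. The coefficient matrix of $p_H(x,y)$ is a $0/1$-matrix with $\iota_H(X)$ distinct rows. Its rank $R$ therefore satisfies $R\le\iota_H(X)\le2^R$. Write
$$p_H=\sum_{i=1}^Rf_i(x)g_i(y),$$
where both $(f_i)$ and $(g_i)$ are linearly independent families of multilinear polynomials. Differentiating shows that $\kappa_H(X)\le R$.

Let $d$ be the Jacobian rank of $(g_i)$. Lemma 6 gives $R\le2^d$. Now work over $K=\mathbb Q(y)$ and consider the multilinear polynomials
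$$\frac{\partial p_H}{\partial y_j}=\sum_if_i(x)\frac{\partial g_i}{\partial y_j}\in K[x].$$
The $f_i$ remain independent over $K$, so these polynomials span a space of dimension $d$. Their Jacobian rank is $\kappa_H(X)$. Lemma 6 now gives $d\le2^{\kappa_H(X)}$. ∎

### 3.2 Making it definable

The function $\kappa_H$ involves a sum over all tuples of sets in $H$, and there is no evident way to express it in CMSO. We first replace $H$ by a system whose polynomial has bounded degree. This uses the following observation of Oum and Seymour [OS2].

**Lemma 8.** Let $\kappa$ be a connectivity function with $\kappa(Y)>k$. There are $A\subseteq Y$ and $B\subseteq V\setminus Y$, each of size at most $k+1$, such that $\kappa(Z)>k$ whenever $A\subseteq Z\subseteq V\setminus B$.

*Proof.* Put $\kappa^*(A,B)=\min\{\kappa(Z):A\subseteq Z\subseteq V\setminus B\}$. In each argument, this function is monotone, submodular, integer-valued and zero at $\emptyset$.

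Start with $A=\emptyset$ and $B=V\setminus Y$. While $\kappa^*(A,B)\le k$, submodularity gives an element of $Y$ whose addition to $A$ increases the value. At most $k+1$ additions are needed. Then fix $A$ and choose a subset of $B$ in the same way. ∎

The next lemma is our use of the height reduction in [Sa]. We regard a family of sets as a unary system.

**Lemma 9 (pruning).** Let $\kappa$ be a connectivity function. Let $\mathcal F$ be a family of sets of order at most $k$ that contains a binary decomposition. Then for every $Y$,
$$\kappa(Y)\le3k\,(2^{\iota_{\mathcal F}(Y)}-1).$$

*Proof.* Colour each node $X$ of the decomposition by the $\sim_Y$-class of $X\cap Y$ with respect to $\mathcal F$. We prove by induction on $j$ that, if at most $j$ colours occur in the subtree at $X$, then
$$\kappa(X\cap Y)\le b_j:=3k(2^j-1).$$

Let $X'\subseteq X$ be a lowest node with the colour of $X$. Since $X'\in\mathcal F$ and $X\cap Y\sim_YX'\cap Y$, the set
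$$Z=(X\cap Y)\cup(X'\setminus Y)$$
belongs to $\mathcal F$. By (1), the set $Z\setminus X'=(X\setminus X')\cap Y$ has order at most $2k$.

If $X'$ is a leaf, then $\kappa(X'\cap Y)\le k$. Otherwise each of its two child subtrees uses at most $j-1$ colours, so $\kappa(X'\cap Y)\le2b_{j-1}$. In either case, $\kappa(X\cap Y)\le3k+2b_{j-1}=b_j$. ∎

**Proposition 10.** Fix $r,k$, and let $H$ be an $r$-ary system with $\operatorname{bw}(\iota_H)\le k$. There is a connectivity function $\lambda$ with $\lambda\preceq\iota_H\preceq\lambda$. For each $c$, the condition $\lambda(X)\le c$ is expressed in $H$ by an MSO formula depending only on $r,k,c$.

*Proof.* Let $S$ consist of the pairs $(A,B)$ such that $|A|,|B|\le k+1$ and some $Z$ satisfies
$$A\subseteq Z\subseteq V\setminus B,\qquad\iota_H(Z)\le k.$$
The last condition says that among any $k+1$ assignments on $Z$, two are equivalent. Thus the binary system $S$ is MSO-definable in $H$. Set $\lambda=\kappa_S$. Lemmas 7 and 4 give $\lambda\le\iota_S\preceq\iota_H$.

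For the converse, let $\mathcal F$ consist of the sets $Y$ such that $(A,B)\in S$ for all $A\subseteq Y$ and $B\subseteq V\setminus Y$ of size at most $k+1$. This family is MSO-definable in $S$. It contains every $Y$ with $\iota_H(Y)\le k$, so it contains a binary decomposition. By Lemma 8 and $\kappa_H\le\iota_H$, we have $\kappa_H\le k$ on $\mathcal F$. Lemmas 7, 9, 4 and 7, in that order, give
$$\iota_H\preceq\kappa_H\preceq\iota_{\mathcal F}\preceq\iota_S\preceq\lambda.$$

It remains to express $\lambda(X)\le c$. The polynomial $p_S$ has degree at most $D=2k+2$. Consider a nonzero $(c+1)\times(c+1)$ minor of its Hessian. Its rows, its columns and any one of its monomials together involve a set $W$ of at most $(c+1)D$ elements.

Setting the variables outside $W$ to zero gives the corresponding minor for $S|_W$, the system of pairs in $S$ contained in $W$. Hence $\lambda(X)>c$ if and only if some $W$ of size at most $(c+1)D$ satisfies $\kappa_{S|_W}(X\cap W)>c$. This depends only on the isomorphism type of $(W,S|_W,X\cap W)$, and a formula can list the finitely many types that qualify. ∎

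## 4. Decomposing a connectivity function

Call a connectivity function $\kappa$ *$(k,N)$-bounded* if:

- $\operatorname{bw}(\kappa)\le k$; and
- for each $c\le k$, the family $\{Z:\kappa(Z)\le c\}$ has index at most $N$ at every set of order at most $k$.

In this section, formulas use the predicates $\kappa(X)\le c$ for $0\le c\le k$.

**Theorem 11.** Every $(k,N)$-bounded connectivity function has a definable decomposition of bounded width. The formula and the bound depend only on $k,N$.

To *contract* a set means to treat it as one element. The *torso* of an internal node $X$ is obtained by contracting each child of $X$ and, if it is nonempty, the complement of $X$. Torsos inherit the index condition. By symmetry, a node is $w$-flat exactly when every subset of its torso has order at most $w$.

A connectivity function on $E$ is *$(s,c)$-unbreakable* if $\kappa(X)<c$ implies $\min(|X|,|E\setminus X|)\le s$. We will increase $c$ one step at a time.

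### 4.1 The inductive step

Let $\kappa$ be $(k,N)$-bounded and $(s,c)$-unbreakable on $E$, with $s\ge1$ and $0\le c\le k$. Fix $U\subseteq E$ with
$$\kappa(U)=c,\qquad|U|>3s,\qquad|E\setminus U|>3s.$$
Put $t=s^2N+3s$ and $s'=2t+s+1$.

Every subset of $U$ with more than $s$ elements has order at least $c$. Call such a subset *tight* if its order is exactly $c$. For tight $X,Y$, the inequalities (1) give:

**(U1)** If $|X\cap Y|>s$, then $X\cap Y$ and $X\cup Y$ are tight.

**(U2)** If $|X\setminus Y|>s$ and $|Y\setminus X|>s$, then both differences are tight.

For a node of a decomposition of $U$, we use the following terms.

- A *terminal* is a non-singleton child.
- A *tight union* is a union of children that is tight.
- The node is *regular* if it and all its terminals are tight and have more than $3s$ elements.
- A regular node is *settled* if each tight union contains at most $s'$ children or omits at most $s'$ children.

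**Proposition 12.** The set $U$ has a definable decomposition in which every internal node is $3sk$-flat or settled.

We first deduce Theorem 11. The next lemma is a version of the known contraction lemma for titanic sets; see [HO].

**Lemma 13.** The torso in $E$ of a regular node has branch-width at most $k$. If the node is settled, its torso is $(s'+1,c+1)$-unbreakable.

*Proof.* Every non-singleton set $Z$ to be contracted has order $c$ and more than $3s$ elements. Each subset of $Z$ with more than $s$ elements has order at least $c$. These properties survive the contraction of sets disjoint from $Z$, so we may contract one set at a time.

In a cubic tree of width at most $k$, choose an edge $e$ with more than $s$ elements of $Z$ on each side. Subdivide $e$ and attach a new leaf representing $Z$. Delete the old leaves of $Z$, remove empty branches and suppress vertices of degree two.

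The new leaf has order $c\le k$. Every other cut has a side $Y\setminus Z$, where $Y$ is a side of an old edge and lies within one side of $e$. Then $|Z\setminus Y|>s$, so $\kappa(Z\setminus Y)\ge\kappa(Z)$. By (1), $\kappa(Y\setminus Z)\le\kappa(Y)\le k$.

For the second assertion, consider a cut of the torso of order at most $c$. One side is a union of children. This side has at most $s$ elements or is tight, so the definition of a settled node gives the bound. ∎

*Proof of Theorem 11.* Assume $|V|\ge2$. For $c=0,\dots,k+1$, we construct a definable decomposition and constants $w_c,s_c$ such that each internal node satisfies one of the following:

1. it is $w_c$-flat;
2. its torso is $(k,N)$-bounded and $(s_c,c)$-unbreakable.

For $c=0$, take $V$ and the singletons, with $s_0=1$.

To pass from $c$ to $c+1$, put $s=s_c$, $s_{c+1}=s'+1$ and $w_{c+1}=\max(w_c,3sk)$. Leave flat nodes unchanged. Let $X$ be any other internal node, and let $E$ be the ground set of its torso.

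If no cut of order $c$ has more than $3s$ elements of $E$ on each side, then $X$ needs no change. Otherwise choose such a cut $(U,E\setminus U)$ as a parameter, and apply Proposition 12 to both sides.

If $X=V$, make these two sides the children of $V$, which becomes $k$-flat. If $X\ne V$, join the roots of the two trees by an edge. For each edge of the resulting tree, add as a node the side that does not contain the element $V\setminus X$. This only re-roots the tree and does not change its torsos.

This is a local construction, and Lemma 13 gives the invariant for $c+1$.

When $c=k+1$, each torso of the second kind has a cut of order at most $k$ with at least a third of its elements on each side. It therefore has at most $3s_{k+1}$ elements. Each element has order at most $k$, so the node is $3s_{k+1}k$-flat. ∎

It remains to prove Proposition 12. For the rest of this section, *flat* means $3sk$-flat.

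### 4.2 Sweeping from a terminal

Let $X$ be a regular node with a terminal $A$. Let $\mathcal L$ be the family of tight unions at $X$ that contain $A$. Call two elements of $X\setminus A$ equivalent if they belong to the same members of $\mathcal L$. The classes, called *blocks*, are unions of children.

**Lemma 14 (sweep).** A local construction replaces $X$ by nodes each of which is flat or is a regular node of one of these two kinds:

- A *step node*. Its children are a set $Y\in\mathcal L$ and the old children in one block $B$. Its only tight unions containing $Y$ are $Y$ and $Y\cup B$.
- A *block node*. Its children are the old children in one block.

*Proof.* By (U1), $\mathcal L$ is closed under union and intersection. For blocks, write $B\le B'$ if every member of $\mathcal L$ containing $B'$ also contains $B$. This is a definable partial order. The members of $\mathcal L$ are exactly the unions of $A$ with a down-set of blocks.

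*There are at most $2c$ mutually incomparable two-element chains.* Suppose that $a_i<b_i$, for $1\le i\le m$, are such chains. We may assume that $b_i$ covers $a_i$.

Take the down-set generated by the $b_i$, remove all $a_i$ and $b_i$, and add $A$. The resulting set $D$ lies in $\mathcal L$. It stays in $\mathcal L$ if, for each $i$, we add nothing, or $a_i$, or $a_i\cup b_i$. Put
$$T_j=D\cup b_1\cup\dots\cup b_j,\qquad M_j=D\cup\bigcup_{i<j}(a_i\cup b_i).$$
Then $M_j\in\mathcal L$ and $T_j\cap M_j=T_{j-1}$. The set $T_j\cup M_j$ contains $b_j$ but not $a_j$, so its order is at least $c+1$. By (1), $\kappa(T_j)\ge\kappa(T_{j-1})+1$. Hence $\kappa(T_m)\ge c+m$.

On the other hand, $\bigcup_ib_i$ is a difference of two members of $\mathcal L$, so $\kappa(T_m)\le3c$. Thus $m\le2c$.

*There is a definable linear preorder extending $\le$ whose classes are antichains.* Call the classes *layers*, and start with a single layer. In each layer that is not an antichain, choose a longest chain $x_1<\dots<x_n$. For a block $B$ in that layer, let $i(B)$ and $j(B)$ count the chain elements strictly below and strictly above $B$. Refine the layer by the lexicographic order of $(i(B),-j(B))$. The new preorder still extends $\le$.

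Suppose that a new layer with counts $i,j$ contains a two-element chain. Maximality of $n$ gives $i+j+2\le n$. No $x_h$ lies in this new layer, because its counts sum to $n-1$. Both elements of the chain $x_{i+1}<x_{i+2}$ are therefore incomparable with the whole new layer.

So refinement decreases the maximum number of mutually incomparable two-element chains in a layer. After $2c$ rounds, all layers are antichains. Each round needs one parameter, the union of the chosen chains.

*Construction of the nodes.* In each layer, choose a block $B_0$ with the largest number of elements. Let $Y$ be the union of $A$ and all earlier layers. Add the step node $Y\cup B_0$.

If the layer has other blocks, add each of them as a node, and add the union of $Y$ with the whole layer. This last node is flat, since each union of its children is a member of $\mathcal L$ or a difference of two members.

Let $B\ne B_0$ be a block in the layer. If $|B|\le3s$, it is flat, because singletons have order at most $k$. Otherwise $|B_0|>3s$ too. Applying (U2) to $Y\cup B$ and $Y\cup B_0$ shows that $B$ is tight. Thus $B$ is an old child or a regular block node. ∎

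### 4.3 Proof of Proposition 12

Two sets *overlap* if they intersect and neither contains the other. We use the theorem of Chein, Habib and Maurer [CHM] on weakly partitive families:

> Let a family of nonempty subsets of a finite set contain the whole set and all singletons. Suppose it is closed under unions, intersections and differences of overlapping members. Its *strong* members, those overlapping no member, form a decomposition. Every other member is a union of children of one node. Each internal node is *prime* (no proper union of two or more children is a member), *complete* (all nonempty unions of children are members), or *linear* (in some ordering of the children, the unions that are members are exactly the intervals).

If $|U|\le t$, the trivial decomposition is settled. Assume $|U|>t$.

**Step 1. Definable clusters.**

Consider the inclusion-minimal sets among the tight sets with more than $t$ elements. Choose a maximal pairwise disjoint family $L_1,\dots,L_n$ of them, and call its members *seeds*. By maximality,
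$$\text{every tight set disjoint from all seeds has at most }t\text{ elements.}\tag{2}$$
The seeds need not be definable. We will merge them into definable sets.

*Claim.* Let $W$ be a union of seeds, and let $Y$ be a maximal tight subset of $W$. Each seed not contained in $Y$ meets $Y$ in at most $s$ elements. At most $sN$ such seeds meet $Y$.

The first assertion follows from (U1) and maximality. Suppose that more than $sN$ such seeds meet $Y$. Then $s+1$ of the nonempty sets $P_j=L_j\cap Y$ are $\sim_Y$-equivalent for the family $\{Z:\kappa(Z)\le c\}$. Number them $P_1,\dots,P_{s+1}$.

Put $Q=L_1\setminus Y$, so $|Q|>s$. Since $P_1\cup Q$ is tight, equivalence shows that every $P_j\cup Q$ is tight. By (U1), their union is tight. This union meets $Y$ in more than $s$ elements, so $Y\cup Q$ is tight. That contradicts maximality and proves the claim.

Write $L_I=\bigcup_{i\in I}L_i$. By (U1) and (U2), the sets $I$ for which $L_I$ is tight, together with $\{1,\dots,n\}$, form a weakly partitive family. At each strong node all of whose children are leaves, colour one child red. Colour all remaining leaves blue. Every internal strong node then contains both colours.

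A *cluster* is a set $L_I$, where $I$ is maximal subject to being monochromatic and $L_I$ being tight. By (U1), the clusters partition the union of the seeds. If $|I|\ge2$, then $I$ consists of leaf children of a complete or linear node. Consequently,
$$\text{the seeds of a cluster can be ordered so that every initial union is tight.}\tag{3}$$

Let $G$ be a cluster, and let $W$ be the union of all seeds of its colour. By (U1), there is a largest tight set $\widehat G$ with $G\subseteq\widehat G\subseteq W$. Using (U2), remove from $\widehat G$, one at a time, the seeds that it meets but does not contain. What remains is a monochromatic tight union of seeds containing $G$, so it equals $G$. By the claim, $\widehat G$ meets at most $sN$ other clusters.

Draw an arc from $G$ to each other cluster met by $\widehat G$. This digraph has out-degree at most $sN$, so it has a proper colouring with $2sN+1$ colours. Combine this colouring with the red–blue colouring. Let $W'$ be the union of the clusters in one resulting class. For each cluster $G\subseteq W'$, we have $\widehat G\cap W'=G$. So $G$ is a maximal tight subset of $W'$.

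Conversely, let $Y$ be a maximal tight subset of $W'$ with more than $t$ elements. Since $t\ge s^2N$, the claim shows that $Y$ contains a seed. By (U1), it contains the cluster $G$ of that seed, and hence equals $G$.

Thus the clusters are exactly the maximal tight subsets of the sets $W'$ that have more than $t$ elements. They are definable with $2(2sN+1)$ parameters. Add them to the decomposition.

**Step 2. Inside the clusters.**

In each cluster, use a parameter to add the first seed in the ordering (3) as a node. This node is settled, by minimality of seeds. If the cluster has further seeds, sweep from the first one.

By (3), each block $B$ lies inside one seed. A tight subset of $B$ therefore has at most $t$ elements or equals $B$. So all resulting step nodes and block nodes are settled.

If $U$ itself is a cluster, we are done. Otherwise it remains to refine the regular node $U$, whose terminals are the clusters. At every node produced below, a tight union containing no terminal has at most $t$ elements, by (2).

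**Step 3. Organizing the terminals.**

Call a regular node *rigid* if it has at least two terminals and every tight union containing two terminals is the whole node. We refine $U$ into flat nodes, rigid nodes, and regular nodes with at most one terminal. This step follows the idea of the skeleton of minimum Steiner cuts [DV].

The *trace* of a tight union is the set of terminals it contains. By (U1) and (U2), the nonempty traces at $U$ form a weakly partitive family. By (U1), each nonempty trace $I$ has a least tight union $m(I)$ with that trace.

If $I\subseteq J$, then $m(I)\cap m(J)$ is tight with trace $I$, so $m(I)\subseteq m(J)$. If $I\cap J=\emptyset$, then $m(I)\setminus m(J)$ is tight with trace $I$, so $m(I)\cap m(J)=\emptyset$.

Add $m(I)$ for every strong trace $I$. This is a local construction. If the largest of these sets is not $U$, then $U$ now has one terminal.

For an internal strong trace $I$, the terminals of $m(I)$ are the sets $m(I')$, where $I'$ ranges over the children of $I$. The traces at $m(I)$ correspond exactly to the old traces $J$ that are unions of children of $I$. Indeed, the two properties of $m$ show that $m(J)$ is a union of children of $m(I)$.

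If $I$ is prime, then $m(I)$ is rigid by its minimality.

If $I$ is complete or linear, sweep from any terminal $A$ of $m(I)$. The traces containing $A$ separate any two other terminals. So each block contains at most one terminal, and each resulting regular node has at most two. At each node with exactly two, add the least tight union containing both. The new node is rigid. The old node, if different, now has one terminal.

**Step 4. Rigid nodes.**

Let $A_1,\dots,A_\ell$ be the terminals of a rigid node. By (U1), there is a largest tight union $M_i$ whose only terminal is $A_i$. Put
$$M_i'=M_i\setminus\bigcup_{j\ne i}M_j.$$
These sets are pairwise disjoint, and they are tight by repeated use of (U2). Add them as nodes. Each new node has one terminal.

We claim that $|M_i\setminus M_i'|\le2t+s$. Fix $i$, and for $j\ne i$ put
$$K_j=M_j\setminus\bigcup_{h<j,\ h\ne i}M_h,\qquad P_j=M_i\cap K_j.$$
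Each $K_j$ is tight by (U2). The sets $P_j$ are disjoint, have union $M_i\setminus M_i'$, and contain no terminal. By (U1) and (2), each has at most $t$ elements. By (U2), removing any union of them from $M_i$ leaves a tight set.

Suppose their total size exceeds $2t+s$. Divide them into two groups, with unions $P$ and $P'$, such that $s<|P|\le s+t$ and $|P'|>t$. Applying (U2) to $M_i\setminus P$ and $M_i\setminus P'$ shows that $P'$ is tight. This contradicts (2) and proves the claim.

At the refined rigid node, a tight union with no terminal has at most $t$ children. A tight union whose only terminal is $M_i'$ lies inside $M_i$, so it has at most $2t+s+1$ children. Any other tight union is the whole node. The node is therefore settled.

**Step 5. At most one terminal.**

A remaining regular node with no terminal is settled by (2). At each remaining node with one terminal, sweep from that terminal. No block contains a terminal, so Lemma 14 and (2) show that all resulting step nodes and block nodes are settled.

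Every internal node is now flat or settled, and we have used boundedly many local constructions. This proves Proposition 12 and completes the proof of Theorem 11. ∎

*Proof of Theorem 1.* Take $\lambda$ from Proposition 10. Since $\lambda\preceq\iota_H$, its branch-width is at most some $k'=k'(r,k)$. For $c\le k'$, the family $\mathcal F_c=\{Z:\lambda(Z)\le c\}$ is MSO-definable in $H$. Hence $\iota_{\mathcal F_c}\preceq\iota_H\preceq\lambda$.

So $\lambda$ is $(k',N)$-bounded for some $N=N(r,k)$. Theorem 11 gives a decomposition of bounded $\lambda$-width that is definable in $H$. Since $\iota_H\preceq\lambda$, its $\iota_H$-width is bounded too. ∎

## 5. Recovering the structure

A flat node may have arbitrarily many unordered children. We show that their contributions can be combined by counting. Related arguments appear in [BO] and in the degree reduction of [Sa].

Fix $w$, and put $Q=\{1,\dots,w\}$ and $m=w+1$. Call two natural numbers *similar* if they are equal, or if both are at least $m$ and they are congruent modulo $m!$.

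For $g:Q^n\to Q$ and $J\subseteq\{1,\dots,n\}$, write $a\sim_Ja'$ if $g(ab)=g(a'b)$ for all assignments $b$ outside $J$.

**Lemma 15.** Suppose that every $\sim_J$ has at most $w$ classes. Then the coordinates can be coloured with a number of colours bounded in terms of $w$, so that $g(x)$ is determined by the similarity classes of the numbers
$$\#\{i:i\text{ has colour }\gamma\text{ and }x_i=q\}.$$

*Proof.* Give two coordinates the same colour if their transposition preserves $g$. This is an equivalence relation.

Suppose there are very many colours. By Ramsey's theorem, there is a set $I$ of $3(3m+1)w+2$ differently coloured coordinates such that all its $m$-element subsets, listed increasingly, induce the same relation $\sim$ on $Q^m$. Since $m>w$, for all letters $e,a$ there are $p<p'$ and $q<q'$ with
$$e^pa^{m-p}\sim e^{p'}a^{m-p'},\tag{4}$$
$$e^q\,a\,e^{m-1-q}\sim e^{q'}a\,e^{m-1-q'}.\tag{5}$$

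Choose $i<j$ in $I$ that divide the rest of $I$ into three zones of size $(3m+1)w$. Let $x$ be any input, and let $x'$ result from exchanging its entries at $i$ and $j$. We show that $g(x)=g(x')$, which contradicts the choice of $I$.

In each zone, some letter occurs at least $3m+1$ times. Let $e$ be such a letter in the left zone. If $a\ne e$ occurs at least $m$ times in another zone, then (4), using copies of $e$ from the left zone, changes some of those copies of $a$ into $e$. By repeating this, we may assume that each zone contains at least $2m+1$ copies of $e$. We make these changes in both $x$ and $x'$, which preserves both values of $g$.

Choose a position $h$ in the middle zone that holds $e$ and has at least $m$ copies of $e$ on each side within that zone. By (5), whenever one of $i,h,j$ holds $e$, its entry can be exchanged with either of the other two without changing $g$. Three such exchanges turn $x$ into $x'$. Thus the number of colours is bounded.

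Now fix a colour class $C$ with at least $m$ coordinates; smaller classes have their counts recorded exactly. The function $g$ is symmetric in $C$. For distinct letters $e,a$, the pigeonhole principle gives a relation (4) on a fixed $m$-element subset of $C$. So there is $1\le\delta\le m$ such that, whenever both letters occur at least $m$ times in $C$, we may change $\delta$ copies of $a$ into $e$ without changing $g$.

In particular, we may change $m!$ copies whenever $a$ occurs at least $m+m!$ times and $e$ at least $m$ times. Any two coordinatewise similar count vectors with total $|C|$ are connected by such changes: repeatedly move $m!$ from a letter in surplus to a letter in deficit. ∎

Now let a decomposition have $\iota_H$-width at most $w$. At each node $X$, number the classes of $\sim_X$ by elements of $Q$, treating unused numbers as copies of the first class. The classes of an assignment on the children determine its class on $X$. This gives a function $g_X:Q^n\to Q$, which satisfies the hypothesis of Lemma 15 because $X$ is $w$-flat.

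Label the tree as follows:

- each leaf records its map $\Sigma\to Q$;
- each non-root node records its colour from Lemma 15, applied at its parent;
- each internal node records the table computing $g_X$ from similarity classes of counts;
- the root records which classes belong to $H$.

The alphabet depends only on $r,w$. An assignment belongs to $H$ exactly when there is an accepting labelling of the nodes by $Q$ that is consistent with the assignment and these tables. This condition is expressible in CMSO. It defines a fixed deterministic transduction Dec, which recovers $H$ on the leaves.

*Proof of Theorem 2.* As noted after Lemma 4, $\operatorname{bw}(\iota_H)$ is bounded on $\mathcal C$. The transduction Enc guesses the parameters of Theorem 1.

Using Lemma 5, it also marks a first child and a different second child at each internal node. It represents that node by the leaf reached by moving to the second child and then following first children. This map is injective and definable. Two copies of $V$ therefore suffice to construct the tree, with the original elements as leaves.

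Next Enc guesses the labels. It checks in CMSO that the result is a labelled tree with leaf set $V$ and that Dec defines the input system on these leaves. If the check succeeds, it outputs the tree. The check guarantees assertion 2 on every input, and the construction above guarantees assertion 1.

If $L$ is recognizable, then $\mathrm{Dec}^{-1}(L)$ is CMSO-definable. Hence so is $\mathrm{Enc}^{-1}(\mathrm{Dec}^{-1}(L))$. This class lies between $L\cap\mathcal C$ and $L$, so it agrees with $L$ on $\mathcal C$. When $L$ itself has bounded MSO width, take $\mathcal C=L$. Conversely, CMSO-definable properties are recognizable, because preimages under transductions preserve definability. ∎

*Proof of Theorem 3.* The decomposition given by Theorem 1 for $H$ has $\iota_{H'}$-width at most $f(w)$. Label it as above, but for the system $H'$. Represent its internal nodes by elements, as in the preceding proof, and take the labels as parameters. The CMSO formula asserting that an accepting labelling exists then defines $H'$ in $H$. ∎
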